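\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\nb}{\nabla}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
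\newcommand{\D}{\mathsf D}
\newcommand{\w}{\mathbf w}

\begin{document}

\title[The fractional hyperbolic $\Phi^4_3$-model with weak dispersion]
{Weak universality for the fractional hyperbolic $\Phi^4_3$-model in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 81T08, 35L71, 35R60}
\keywords{weak universality; stochastic fractional wave equation; Gibbs measure; probabilistic scaling}

\begin{abstract}
We construct the stationary dynamics of the stochastic damped cubic wave equation on $\T^3$ with dispersion $(1-\Delta)^\al$ and space-time white noise for every $\frac67<\al\le1$. We show that it is the common limit in law, globally in time, of a class of equations with polynomial nonlinearities. The exponent $\frac67$ is critical for the probabilistic scaling; both existence and universality were previously known for $\al>1$. The proof uses no ansatz for the solution. We transport the Gibbs measure to a Gaussian measure, one scale at a time, and prove that the resolvent of the dynamics preserves smoothness in the new coordinates.
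\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The fractional hyperbolic $\Phi^4_3$-model is the formal equation
\begin{equation}\label{formal}
\dt^2u+\dt u+(1-\Delta)^\al u+\lambda u^3-\infty\cdot u=\sqrt2\,\xi
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$, where $\lambda>0$ and $\xi$ is a space-time white noise. Two questions arise. Do renormalized approximations of \eqref{formal} converge? If so, do weakly nonlinear equations with other potentials have the same limit? The second property is called weak universality.

For parabolic equations, weak universality goes back to Hairer-Quastel \cite{HQ}. The $\Phi^4_3$-model was treated by Hairer-Xu \cite{HX} and Furlan-Gubinelli \cite{FG}. Its fractional version is understood in the whole parabolic subcritical range $\al>\frac34$; see Duch \cite{Du}, Duch-Gubinelli-Rinaldi \cite{DGR}, and Esquivel-Weber \cite{EW}.

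For wave equations in two dimensions, weak universality was proved locally in time by Gubinelli-Koch-Oh \cite{GKO} and globally by Sun-Tzvetkov-Xu \cite{STzX}. In three dimensions, Liu-Tzvetkov-Wang \cite{LTzW} solved \eqref{formal} for $\al>1$ and proved universality for $\al>\frac98$. Liu \cite{Liu} extended universality to $\al>1$ and named $\al=1$ as the eventual goal. At $\al=1$, the cubic equation without noise and damping was solved by Bringmann-Deng-Nahmod-Yue \cite{BDNY} with an elaborate paracontrolled ansatz. It is asked in \cite[Subsection~1.3]{LTzW} whether invariant dynamics exist for $\al\le1$, down to the threshold given by the probabilistic scaling of Deng-Nahmod-Yue \cite{DNY2}.

That threshold is $\al=\frac67$; see Remark~\ref{R:scaling}. For $\al<1$, the cubic Picard iterate has negative regularity $\frac92(\al-1)$, and its gain over the linear solution vanishes as $\al\downarrow\frac67$. One therefore does not expect an expansion of fixed length to cover the range. In this paper, we answer both questions for all $\frac67<\al\le1$, in the sense of convergence in law.

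\subsection{The macroscopic model}
Throughout, $\frac67<\al\le1$ and
\[
\om=\jb\nb^\al,\qquad \be=\tfrac32-\al,\qquad \ka=7\al-6\in(0,1].
\]
Fix a smooth $\chi:\R_+\to[0,1]$ that equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. For dyadic $N$, put $\chi_N=\chi(\jb\nb/N)$. Given an even polynomial $V$, consider
\begin{equation}\label{macro}
\begin{gathered}
\dt^2u_N+\dt u_N+\om^2u_N+\chi_NV_N'(\chi_Nu_N)=\sqrt2\,\xi,\\
V_N(y)=N^{4\be}V(N^{-\be}y)+\tfrac12\gamma_Ny^2 .
\end{gathered}
\end{equation}
This is the rescaled weakly nonlinear model of \cite{LTzW,Liu}, with a smooth frequency cutoff and a mass counterterm $\gamma_N$.

Let $\mathfrak g$ be the centered Gaussian measure with covariance $\om^{-2}$. Let $\sigma_N$ be the variance of $\chi_Nu(x)$ under $\mathfrak g$, and let $\sigma=\lim N^{-2\be}\sigma_N$. The averaged potential is
\[
\jb V(y)=\E\,V\big(y+\mathcal N(0,\sigma)\big)=\sum_j\bar a_jy^{2j}.
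\]
We call $V$ \emph{admissible with coupling} $\lambda>0$ if
\begin{equation}\label{adm}
\bar a_1=0,\qquad 4\bar a_2=\lambda,\qquad y\jb V'(y)>0\quad\text{for }y\ne0 .
\end{equation}
The choice $\jb V(y)=\lambda y^4/4$ gives the renormalized cubic equation.

\subsection{Gibbs measure for the macroscopic model}
Let
\[
d\rho_N=Z_N^{-1}\exp\Big(-\int_{\T^3}V_N(\chi_Nu)\,dx\Big)d\mathfrak g .
\]
Equation \eqref{macro} consists of a finite-dimensional Langevin system and a linear equation. It is globally well-posed and preserves $\rho_N\otimes\mathfrak w$, where $\mathfrak w$ is the white noise measure.

\begin{theorem}\label{T:meas}
Let $\frac67<\al\le1$ and $\lambda>0$. There is a non-Gaussian probability measure $\rho$, depending only on $\al,\lambda,\chi$, with the following property. For every admissible $V$ with coupling $\lambda$, there are constants $\gamma_N$ such that, for every $\eps>0$, $\gamma_N=O(N^{6-6\al+\eps})$ and $\rho_N\to\rho$ weakly on $H^{\al-\frac32-\eps}(\T^3)$.
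\end{theorem}

Since $\gamma_N=o(N^{2\be})$, the counterterm is a vanishing perturbation of $V$. For quartic potentials, fractional $\Phi^4_3$-measures were already constructed in \cite{DGR}. We give a separate proof because the dynamical problem requires bounds on effective potentials.

\subsection{Dynamical convergence}
Our main result is the following.

\begin{theorem}\label{T:dyn}
Let $\frac67<\al\le1$ and $\lambda>0$. There is a stationary, stochastically continuous Markov process $(u,\dt u)$ with marginal $\rho\otimes\mathfrak w$, whose law depends only on $\al,\lambda,\chi$, with the following property. Let $V$ and $\gamma_N$ be as in Theorem~\ref{T:meas}, and let $u_N$ solve \eqref{macro} with initial law $\rho_N\otimes\mathfrak w$. Then
\[
u_N\longrightarrow u\quad\text{in law in }C\big(\R_+;H^{\al-\frac32-\eps}(\T^3)\big)
\]
for every $\eps>0$. Moreover, the finite-dimensional distributions of $(u_N,\dt u_N)$ converge to those of $(u,\dt u)$.
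\end{theorem}

The proof has three steps. First, a triangular change of variables makes a slight modification of the Gibbs measure exactly Gaussian. The interaction at frequency $K$ becomes a divergence-form operator $\nb^*\Omega_K\nb$, where $\Omega_K$ is an antisymmetric matrix. Up to a small error, $\Omega_K$ is an explicit Wick polynomial of size $K^{3-3\al}$.

Second, we show that time averaging along the \emph{nonlinear} flow reduces the operator norm of $\Omega_K$ to $K^{-\ka/2}$. This is false for the most obvious choice of $\Omega_K$, because of nearly trivial resonances. We remove them by using the fact that different matrices represent the same operator.

Third, we estimate all derivatives of the resolvent. Each estimate loses one derivative and gains a small power of the cutoff. A finite induction over time scales closes this hierarchy.

Several tools are borrowed. The renormalization group is that of Polchinski \cite{Po} and Brydges-Kennedy \cite{BK}. The transport map is due to Kim-Milman \cite{KM}; its link with the Polchinski flow appears in \cite{Sh}. Gubinelli-Perkowski \cite{GP} studied a singular equation through its generator on Fock space. Bounding random matrices through flattenings and moments follows \cite{HP,DNY1}. The null form in Proposition~\ref{P:tensor} is related to the sine cancellation of \cite{Br,BDNY}, and the twisted derivatives in Section~\ref{S:dyn} come from hypocoercivity \cite{Vi}.

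\begin{remark}\label{R:scaling}
The scaling threshold is given as $\frac56$ in \cite{LTzW}. That value results if there are about $K^8$ quadruples of frequencies of size $K$ with
\[
n_1+n_2=n_3+n_4,\qquad|\om(n_1)+\om(n_2)-\om(n_3)-\om(n_4)|\le1 .
\]
However, the $K^6$ pairs $(n_1,n_2)$ fall into $O(K^{3+\al})$ classes according to $n_1+n_2$ and the integer part of $\om(n_1)+\om(n_2)$. By Cauchy-Schwarz, there are at least $cK^{9-\al}$ such quadruples. At frequency $K$, the ratio of the variances of the cubic iterate and the linear solution thus scales as $K^{6-7\al}$, and the threshold is $\frac67$.
\end{remark}

\begin{remark}
The convergence in Theorem~\ref{T:dyn} is in law, whereas \cite{LTzW,Liu} obtain pathwise convergence for $\al>1$. We do not prove pathwise well-posedness. The proof uses the noise and the damping, and $\gamma_N$ is defined implicitly. We make no claim for $\al\le\frac67$.
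\end{remark}

\section{Notations and preliminary lemmas}

\subsection{Phase space}
The letters $K,L,M,N$ denote dyadic numbers, and $A$ is an arbitrarily large exponent. Given a large dyadic $K_0$, put
\[
\eta_{K_0}=\chi_{K_0},\qquad\eta_K=(\chi_K^2-\chi_{K/2}^2)^{1/2}\quad(K>K_0).
\]
For $K>K_0$, the symbol of $\eta_K$ is supported in $K/4\le\jb n\le K$. Let $\cH$ be the Euclidean space of $z=(q,p)=(q_K,p_K)_{K_0\le K\le L}$, where $q_K,p_K$ are real trigonometric polynomials with frequencies in the support of $\eta_K$, with the $L^2$-norm. Its dimension is $O(L^3)$.

Let $S_t$ be the orthogonal flow $\dot q=\om p$, $\dot p=-\om q$. It has a complex orthonormal eigenbasis indexed by $(n,\pm,K)$, with eigenvalues $e^{\pm it\om(n)}$. Boundedly many $K$ occur for each $n$. From now on, $\nb$ denotes the gradient in the field variables. Unless stated otherwise, tensors carry the Hilbert-Schmidt norm.

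We consider families indexed by $L$ and by other parameters, such as $N\ge L$, and all bounds are uniform in the latter. We write $a\prec b$ if, for all $\eps,A>0$ and all large $L$,
\[
a\le L^\eps b+L^{-A}
\]
outside an event of probability at most $L^{-A}$. A smooth Hilbert-valued function $F$ is \emph{moderate} if $\|\nb^kF\|_{L^r}\le L^{C(k,r)}$ for all $k\ge0$ and $r<\infty$. By H\"older's inequality, the exceptional events above are negligible in expectations of moderate functions. We use this without further comment.

On a Gaussian space, put $\|F\|_k^2=\sum_{j\le k}\E|\nb^jF|^2$. We call $F$ \emph{regular} if it is moderate and $\|F\|_k\prec1$ for all $k$.

\subsection{Tools from stochastic analysis}
Under the standard Gaussian measure, $\nb_i^*=z_i-\nb_i$. A tensor $c$ of order $r$ defines a matrix of Wick polynomials
\[
\Omega_{ii'}(z)=\ :\!c(i,i',z,\dots,z)\!:\,.
\]
For a set $I$ of indices, let $\|c\|_I$ be the norm of $c$ as an operator from the indices in $I$ to the remaining ones. Let $\|c\|_\flat$ be the maximum of $\|c\|_I$ over all $I$ containing exactly one of the two matrix indices. We view $\nb^j\Omega$ as a matrix from the index $i'$ to the other $j+1$ indices.

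A Wick monomial is a sum of products of $\nb^*$ and $\nb$ with every $\nb^*$ on the left. Both operators are bounded from $\|\cdot\|_{k+1}$ to $\|\cdot\|_k$ \cite[Chapter~1]{Nu}. Hence, independently of the dimension,
\begin{equation}\label{fock}
\|(\nb^j\Omega)F\|_k\les\|c\|_\flat\|F\|_{k+r},\qquad
\|\nb^*\Omega\nb F\|_k\les\|c\|_\flat\|F\|_{k+r}.
\end{equation}
An antisymmetric $\Omega$ is the Wick ordering of a polynomial two-form, and
\begin{equation}\label{euler}
\nb^*\Omega\nb=\sum_{i'}:\!c(z,i',z,\dots,z)\!:\nb_{i'} .
\end{equation}
Thus the operator depends only on the contraction of the two-form with the vector field $z$.

\subsection{An endpoint Young estimate}
For a path on $[0,\tau]$, where $\tau\le1$, set
\[
\|F\|_{C^{1/2}_\tau}=\sup_t\|F_t\|+\tau^{1/2}\sup_{s\ne t}|t-s|^{-1/2}\|F_t-F_s\|.
\]

\begin{lemma}\label{L:young}
Let $T_t$ be multilinear maps between Banach spaces, with $\|T_t\|\le L^C$ and $\|\int_s^tT\|\le a|t-s|^{1/2}$ on $[0,\tau]$. Then the map
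\[
(F^1,\dots,F^l)\longmapsto\int_0^\cdot T_s(F^1_s,\dots,F^l_s)\,ds
\]
has norm $\prec a\tau^{1/2}$ on $C^{1/2}_\tau$.
\end{lemma}

\begin{proof}
Take paths of norm one. Divide $[s,t]$ into $2^i$ equal intervals and freeze the paths at their left endpoints. For $i=0$, the integral is at most $a|t-s|^{1/2}$. Passing from $i$ to $i+1$ changes it by $O(a|t-s|\tau^{-1/2})$. After $O_A(\log L)$ steps, the remaining error is at most $L^{-A}|t-s|$.
\end{proof}

\section{Integer lattice-counting estimates}

\begin{lemma}\label{L:count}
For $H,w\ge1$, $k\in\Z^3$, and $\zeta\in\R$,
\[
\#\{n:\jb n\sim H,\ |\om(n)\pm\om(k-n)-\zeta|\le w\}\les wH^{3-\al}\big(1+H/\jb k\big).
\]
For the sign $+$, the last factor can be omitted.
\end{lemma}

\begin{proof}
We may assume that $H$ is large. Since $\om$ is Lipschitz, it suffices to bound the volume of the corresponding set with $w$ replaced by $Cw$. For $k\ne0$, use the coordinates $r_1=|n|$ and $r_2=|k-n|$, in which $dn=2\pi|k|^{-1}r_1r_2\,dr_1dr_2$. The variable $r_2$ lies within $O(H)$ of $|k|$. For fixed $r_2$, the variable $r_1$ lies in an interval of length $O(wH^{1-\al})$. This gives the bound, which is trivial for $k=0$. For the sign $+$ and $|k|\ll H$, the radial derivative of the phase is $\gtrsim H^{\al-1}$, and we use polar coordinates instead.
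\end{proof}

Fix $K_0<K\le L$, $r\ge4$, and $\mu\ge1$. Consider the linear fields
\[
Y=\om^{-1}\eta_Kq_K,\qquad X=\om^{-1}\sum_{K'\le K}e_{K'}q_{K'},\qquad\pi=\sum_{K'\le K}e'_{K'}p_{K'} .
\]
Here $e_{K'},e'_{K'}$ are real even Fourier multipliers, bounded by $1$, that agree where $\om(n)\ge\mu$.

\begin{proposition}\label{P:tensor}
The operator associated with the two-form
\[
K^{(4-r)\be}\int_{\T^3}X^{r-2}\,dY\wedge d\pi\,dx
\]
equals $\nb^*\Omega\nb$ for an antisymmetric $\Omega$ whose tensor $c$ satisfies
\begin{equation}\label{flat}
\Big\|\int_0^\tau S_{-t}^{\otimes r}c\,dt\Big\|_\flat\prec K^{-\ka/2}\tau^{1/2},\qquad0<\tau\le\mu^{-1}.
\end{equation}
This tensor involves only the coordinates occurring in $X,Y,\pi$. The range of $\Omega$ lies in the span of the $p$-directions and the directions with $\om(n)\gtrsim\min(\mu,K^\al)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: choice of $\Omega$.} Let $Y,\pi$ carry the frequencies $n_1,n_2$, and let the copies of $X$ carry $n_3,\dots,n_r$. These frequencies sum to zero. For $r>4$ we keep the given form. For $r=4$, let $\mathcal S$ be the set where
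\[
|n_1+n_3|<\min\big(|n_1+n_2|,\,|n_1+n_4|,\,\tfrac1{10}|n_2|,\,\tfrac1{10}|n_4|\big),\qquad\om(n_2),\om(n_4)\ge\mu .
\]
This set is disjoint from its image under $n_3\leftrightarrow n_4$, and the two sets contribute equally. We combine their contributions and, on $\mathcal S$, replace $2X_3X_4\,dY_1\wedge d\pi_2$ by
\begin{equation}\label{gauge}
X_3\,dY_1\wedge d(X_4\pi_2)-X_3Y_1\,d\pi_2\wedge dX_4 .
\end{equation}
Both forms have contraction $2X_3X_4(Y_1d\pi_2-\pi_2dY_1)$ with $z$. By \eqref{euler}, the operator is unchanged. The last two assertions of the proposition are now clear.

On $\mathcal S$ we have $|n_2|\sim|n_4|$ and $\jb{n_3}\sim K$. The set is symmetric in $n_2,n_4$, and at these frequencies $\pi$ is the time derivative of $X$ under $S_t$. We may therefore symmetrize $X_4\pi_2$. Its coefficient in the eigenbasis is then
\begin{equation}\label{null}
O\Big(\frac{|{\pm}\om(n_2)\pm\om(n_4)|}{\om(n_2)\om(n_4)}\Big),
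\end{equation}
which gains a factor $|n_2+n_4|/|n_4|$ when the signs are opposite.

\smallskip\noindent
\textbf{Step 2: reduction to counting.} Fix the signs and localize to $\jb{n_l}\sim Kx_l$, at a logarithmic cost. In all cases,
\[
|c|^2\les K^{6-6\al-3(r-2)}\prod_{l\ge3}x_l^{-2\al}.
\]
Fix a partition $I,I^c$ separating the matrix indices. Put $w=1/\tau$ and $\theta_I=\sum_{l\in I}\pm\om(n_l)$. Apply Cauchy-Schwarz in time, and then Plancherel's theorem with a majorant of $\mathbf 1_{[0,\tau]}$ of bandwidth $w$. This bounds the $\|\cdot\|_I$-norm of the integral in \eqref{flat} by
\begin{equation}\label{oneside}
C\tau\sup_\zeta\|c\,\mathbf 1_{|\theta_I-\zeta|\le w}\|_I .
\end{equation}
By duality, we may use $\theta_{I^c}$ instead.

On each side, fix an index of highest frequency, and call the other $r-2$ indices \emph{free}. We claim that $\prod_{l\ge3}x_l^{-2\al}\les\prod_{l\text{ free}}x_l^{-2\al}$. This is clear when the indices $1$ and $2$ lie on opposite sides. For the last term of \eqref{gauge}, it follows from $x_1\sim x_3\sim1$ and $x_2\sim x_4$, since the index $1$ shares a side with $2$ or $4$.

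Without the restriction on $\theta_I$, Schur's test therefore gives
\[
\|c\|_I^2\les K^{6-6\al}\prod_{l\text{ free}}x_l^{3-2\al}.
\]
Now apply Lemma~\ref{L:count} to a free index $l$ and the highest index on its side, and let $k$ be the sum of their frequencies. This inserts the factor
\[
w(Kx_l)^{-\al}\Delta,\qquad\Delta=1+Kx_l/\jb k .
\]
Since $3-3\al\ge0$, we obtain the bound $wK^{-\ka}$, and hence \eqref{flat}, once $\Delta$ is removed.

\smallskip\noindent
\textbf{Step 3: removal of $\Delta$.} Suppose that a side has two free indices $l,l'$. The average of $\Delta$ over $n_{l'}$ is $O(x_{l'}^{-1})$, which is absorbed by $x_{l'}^{3-2\al}$.

Otherwise $r=4$ and each side has two indices. The matrix is then block diagonal in the total frequency $k$ of a side. Consider first the entries for which one of the other two pairings has a frequency sum of length at most $|k|$. Given the frequencies on one side, the other side then has $O(\jb k^3)$ choices. Let $H\le H'$ be the sizes of the two free frequencies, and apply Lemma~\ref{L:count} on the side of $H$. If $\jb k\le H$, the count on the other side gains $(\jb k/H')^3$, which absorbs $\Delta$.

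By the definition of $\mathcal S$, the remaining entries belong, up to relabeling, to the partition $\{1,3\},\{2,4\}$. We count on the side $\{2,4\}$. For the first term of \eqref{gauge}, either the signs agree and $\Delta$ is absent, or \eqref{null} absorbs it. For the unchanged part, there are two possibilities. If $|k|\ge\frac1{10}\min(|n_2|,|n_4|)$, then $\Delta\les1$. If $\min(\om(n_2),\om(n_4))<\mu\le w$, then $w(Kx_l)^{-\al}\gtrsim1$ and the trivial count suffices.
\end{proof}

\section{Renormalization of the Gibbs measures}

\subsection{Effective potentials}
Set
\[
R_K=K^\be\log K,\qquad\ell_K=e^{\sqrt{\log K}},\qquad\epsilon_K=\ell_K^2K^{-2\al}R_K^2=K^{3-4\al+o(1)} .
\]
Let $B_K$ be the ball of radius $R_K$ in $C(\T^3)$. For a kernel $T$, let $\|T\|_{[K]}$ be the larger of
\[
\sup_x\int(1+K|x-y|)\,|T(x,dy)|
\]
and the same quantity for its transpose. This is an algebra norm. It increases with $K$ and dominates the operator norms on $L^2$ and $L^\infty$. The covariance $C_K=(\chi_K^2-\chi_{K/2}^2)\om^{-2}$ satisfies $\|C_K\|_{[K]}\les K^{-2\al}$.

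For a functional $F$ at scale $K$, put $|F|_1=\|\nb F\|_{L^\infty}$. For $j\ge2$, let $|F|_j$ be the norm of $\nb^jF$ as a map from $(L^\infty)^{j-2}$ to kernels with the norm $\|\cdot\|_{[K]}$.

Expanding in Hermite polynomials, we have $V_N(y)=v_N(y)+\frac12m_Ny^2+\text{const}$, where
\[
v_K(y)=\sum_{j\ge2}\bar a_{j,N}N^{(4-2j)\be}H_{2j}(y;\sigma_K),\qquad\bar a_{j,N}\to\bar a_j .
\]
Since $\bar a_1=0$, comparing $\sigma_N$ with an integral gives $m_N-\gamma_N=O(N^{2-2\al}\log N)$. Put $P_K(\ph)=\int v_K(\ph)\,dx$. For $N\ge N_0(V)$,
\begin{equation}\label{vbound}
|v_K^{(j)}(y)|\les_j\ell_KR_K^{4-j}\qquad(|y|\le2R_K),
\end{equation}
with constants depending on $V$ only through $\lambda$. Indeed, the terms of degree at least six are negligible for $K\le\sqrt N$, and cost a power of $\log K$ otherwise.

We define even, translation-invariant functionals by downward induction, starting from $U_N(\ph)=\int V_N(\ph)\,dx$. Write
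\[
U_K=P_K+\tfrac12\jb{\cdot,\Sigma_K\cdot}+W_K,\qquad\nb^2W_K(0)=0 .
\]
Then $\Sigma_K$ is a Fourier multiplier; let $m_K$ be its value at $n=0$. Fix a smooth odd nondecreasing $\Theta$, equal to the identity on $[-1,1]$ and constant on $[2,\infty)$, with $|\Theta|\le\frac65$. Define
\begin{align*}
U_K^\sharp(\ph)&=\big(P_K+\tfrac12\jb{\cdot,\chi_{2K}\Sigma_K\cdot}+W_K\big)\big(R_K\Theta(\ph/R_K)\big),\\
U_{K,t}(\ph)&=-\log\E\exp\big(-U_K^\sharp(\ph+\sqrt{1-t^2}\,\zeta_K)\big),\qquad U_{K/2}=U_{K,0},
\end{align*}
where $0\le t\le1$ and $\zeta_K$ is Gaussian with covariance $C_K$. Note that $U_K^\sharp=U_K$ on elements of $B_K$ with frequencies $\jb n\le K$. Let $P_{K,t}(\ph)=\E P_K(\ph+\sqrt{1-t^2}\,\zeta_K)$, so that $P_{K,0}=P_{K/2}$.

\begin{proposition}\label{P:RG}
There is $K_*=K_*(\al,\lambda,\chi)$ such that, for large $N$, one can choose $\gamma_N=O(N^{6-6\al+o(1)})$ with the following properties for $K_*\le K\le N$.
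\begin{enumerate}
\item[(i)] $|U_{K,t}|_j\les_j\ell_KR_K^{4-j}$ everywhere, for $j\ge1$.
\item[(ii)] $|U_{K,t}-P_{K,t}|_j\les_j\epsilon_KR_K^{4-j}\log K$ on $\frac9{10}B_K$, for $j\ge2$.
\item[(iii)] If $\theta>0$ and $K\ge K(\theta,V)$, then $\ph(x)\nb U_K^\sharp(\ph)(x)\ge0$ wherever $|\ph(x)|\ge\theta R_K$.
\item[(iv)] For fixed $K$, the first four derivatives of $U_K^\sharp$ converge uniformly as $N\to\infty$. The limits depend on $V$ only through $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: one scale.} Assume for now that $|m_{K'}|\le K'^{2\be}$ for $K'\ge K$. Put $T_K=\Sigma_{K/2}-\chi_{2K}\Sigma_K$. We prove inductively that
\begin{equation}\label{ind}
|W_K|_j\le A_j\epsilon_KR_K^{4-j}\ \text{ on }\tfrac65B_K\quad(j\ge4),\qquad\|T_K\|_{[K]}\les\epsilon_KR_K^2 .
\end{equation}
By evenness and Taylor's formula, the first bound extends to $1\le j\le3$. We have $\chi_{2K}\Sigma_K=\chi_{2K}(m_N+\sum_{K'>K}T_{K'})$. Subtract from each $T_{K'}$ its value at $n=0$ and use the first moment in its norm. Since $6-6\al<1$, this gives
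\begin{equation}\label{sigma}
\|\chi_{2K}\Sigma_K\|_{[K]}\les|m_K|+\sum_{K'>K}\frac K{K'}\|T_{K'}\|_{[K']}\les|m_K|+\epsilon_KR_K^2 .
\end{equation}
Together with \eqref{vbound}, this proves (i) for $t=1$. The constants are independent of the $A_j$ as long as $A_j\epsilon_K\le1$.

With $s=1-t^2$, the functional $U=U_{K,t}$ solves
\begin{equation}\label{polch}
\partial_sU=\tfrac12\operatorname{Tr}(C_K\nb^2U)-\tfrac12\jb{\nb U,C_K\nb U}.
\end{equation}
Thus $\nb^jU$ solves a diffusion equation with drift $-C_K\nb U$ and with a source bounded by
\[
C_jK^{-2\al}\sum_{\substack{a+b=j+2\\2\le a,b\le j}}|U|_a|U|_b .
\]
The maximum principle now gives (i) for all $t$. For $j=2$ we use $K^{-2\al}\ell_KR_K^2\ll1$, and for $j>2$ the equation is linear in $\nb^jU$. The probabilistic representation of the same equation gives
\begin{equation}\label{rep}
\nb^jU_{K,t}(\ph)=\E\,\nb^jU_K^\sharp(\ph+\sqrt s\,\zeta_K+e)+O(\epsilon_KR_K^{4-j}),
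\end{equation}
where the integrated drift satisfies $\|e\|_{L^\infty}\les K^{-2\al}\ell_KR_K^3$.

If $\ph\in\frac9{10}B_K$, the argument on the right lies in $B_K$ except with probability $O(K^{-A})$. There $\Theta$ acts as the identity. Dropping $e$ from the term $P_K$ costs $O(\epsilon_KR_K^{4-j})$ by \eqref{vbound}. Since $\frac65B_{K/2}\subset\frac9{10}B_K$, we obtain the bound on $T_K$ and
\[
|W_{K/2}|_j\le(A_j+C_j)\epsilon_KR_K^{4-j}\qquad(j\ge4).
\]
The ratio $\epsilon_K/\epsilon_{K/2}$ tends to $2^{3-4\al}<1$, so the induction closes for large $A_j$. We choose $K_*$ so that $A_j\epsilon_K\le1$ for $j\le5$. For each larger $j$, the finitely many scales where this fails only affect the constants.

\smallskip\noindent
\textbf{Step 2: the mass.} The number $m_K$ depends continuously on $m_N$, and
\[
|m_{K/2}-m_K|\le C\epsilon_KR_K^2\le K^{2\be}-(K/2)^{2\be}.
\]
By the intermediate value theorem, there are nested intervals of values of $m_N$ on which $m_K$ has range exactly $[-K^{2\be},K^{2\be}]$. In the last one, choose $m_N$ so that $m_{K_*}=0$. Summing the increments upwards gives $|m_K|\les\epsilon_KR_K^2\log K$. This proves the bound on $\gamma_N$, and (ii) follows from \eqref{rep}.

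By \eqref{adm}, $\jb V'(y)/y^3\ge c(1+|y|^{\deg V-4})$. Since $\sigma_K=o(R_K^2)$, it follows that $v_K'(y)/y^3\ge c/2$ for $|y|\ge\theta R_K$. The other terms in the gradient are $o(R_K^3)$, which proves (iii).

\smallskip\noindent
\textbf{Step 3: convergence.} Take two systems with the same $\lambda$ and cutoffs $N,N'\to\infty$, and denote differences by $\delta$. Put
\[
D_K=\sup_{\frac65B_K}|\delta W_K|_4+R_K^{-2}\|\chi_{2K}\delta\Sigma_K\|_{[K]},\qquad D=\sup_K\limsup_{N,N'}D_K<\infty .
\]
At each fixed scale, $\delta P_K\to0$. The difference of two solutions of \eqref{polch} solves a linear equation with the averaged drift. Thus, for $j\le4$, \eqref{rep} holds for differences with error $O(\epsilon_KD_KR_K^{4-j})+o(1)$. With suprema taken over the respective balls,
\begin{align*}
\sup|\delta W_{K/2}|_4&\le\sup|\delta W_K|_4+C\epsilon_KD_K+o(1),\\
\|\delta T_K\|_{[K]}&\les R_K^2\big(\sup|\delta W_K|_4+\epsilon_KD_K\big)+o(1).
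\end{align*}
Sum the first inequality over scales, using \eqref{ind} for the tail. This gives $\limsup\sup|\delta W_K|_4\les\epsilon_KD$. The second inequality, the first bound in \eqref{sigma}, and $\delta m_{K_*}=0$ then give $\limsup D_K\les D\epsilon_K\log K$. For large $K_*$, this forces $D=0$.
\end{proof}

\subsection{Large fields}
From now on, $\gamma_N$ is fixed as above. Let $\nu_K$ be the probability measure proportional to $e^{-U_K^\sharp(\chi_Ku)}d\mathfrak g$.

\begin{lemma}\label{L:large}
For every $\theta>0$, we have $\nu_K(\|\chi_Ku\|_{L^\infty}>\theta R_K)=O(K^{-A})$, uniformly in $N$. For $K=N$, the same holds for $\rho_N$.
\end{lemma}

\begin{proof}
We may assume that $\theta$ is small. Under $\nu_K$, the field $\ph=\chi_Ku$ is stationary for
\begin{equation}\label{heat}
(\dt+\om^2)\ph=-\chi_K^2F+\sqrt2\chi_K\xi,\qquad F=\nb U_K^\sharp(\ph).
\end{equation}
The density of $\nu_K$ is at most $e^{K^C}$. Hence, outside an event of probability $O(K^{-A})$, the relevant modes of $u(0)$ are at most $K^C$, and the stochastic convolution is bounded by $\theta R_K$ on $[0,K]\times\T^3$.

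Let $w$ solve $(\dt+\om^2)w=-F$ with $w(0)=\ph(0)$. Since
\[
\int_0^\infty\|e^{-s\om^2}(1-\chi_K^2)\|_{L^\infty\to L^\infty}\,ds\les K^{-2\al},
\]
Proposition~\ref{P:RG}(i) gives $|\ph-w|\le2\theta R_K$. By part (iii), $wF\ge0$ wherever $|w|\ge3\theta R_K$. As $\al\le1$, the kernel of $e^{-t\om^2}$ is positive and has mass $e^{-t}$. The maximum principle gives $|w(t)|\le3\theta R_K+K^Ce^{-t}$. Thus $\|\ph(K)\|_{L^\infty}\le6\theta R_K$, and stationarity proves the first claim.

For $\rho_N$, the force is unbounded. Write $V_N'=g+h$, where $g$ is nondecreasing, $|h|\les N^{3\be}$, and $h(y)=0$ for $|y|\ge CN^\be$. Let $\ph=\chi_Nu$ be the stationary solution. Let $\psi=\chi_Nu'$ solve \eqref{heat} with the same noise, with $F=g(\psi)+h(\ph)$, and with zero data. Monotonicity of $g$ shows that $\|u-u'\|_{L^2}$, restricted to the support of $\chi_N$, decays like $e^{-t}$. The preceding argument applies to $\psi$ until it leaves $B_N$, and shows that it stays in $6\theta B_N$ on $[0,N]$. Hence $\ph(N)\in7\theta B_N$.
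\end{proof}

\section{Representation of the Gibbs measures and of the generator}

\subsection{Gaussian coordinates}
Fix $K_0\ge K_*$. We use one field $u_K$ for each scale, with frequencies in the support of $\eta_K$, and put
\[
\ph_K=\sum_{K_0\le K'\le K}\eta_{K'}u_{K'} .
\]
A potential $\cV$ defines the \emph{lifted system}
\begin{equation}\label{lift}
\dot u_K=p_K,\qquad\dot p_K=-p_K-\om^2u_K-\nb_{u_K}\cV+\sqrt2\,\xi_K,
\end{equation}
with independent white noises. We always start it from its Gibbs measure.

Take first $\cV=U_N(\ph_N)$. The vector $(\eta_K(n))_{K\le N}$ has length $\chi_N(n)$. After a rotation at each frequency, \eqref{lift} therefore splits into \eqref{macro} for $u=\chi_N^{-1}\ph_N$ and independent linear equations. Frequencies where $\chi_N$ vanishes are linear and play no role.

The \emph{modified system} at level $L\le N$ has components $K_0\le K\le L$ and potential
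\[
\cV^L=U_L^\sharp(\ph_L)+\sum_{K_0\le K<L}(U_K^\sharp-U_K)(\ph_K).
\]
Under its Gibbs measure, the conditional law of $u_K$ given the lower components is proportional to $e^{-U_K^\sharp(\ph_K)}d\mathfrak g(u_K)$. In particular, these measures are consistent as $L$ varies.

Define $u_K=u_{K,1}$ in terms of $q$ by solving, successively in $K$,
\begin{equation}\label{transport}
\partial_tu_{K,t}=-\om^{-2}\eta_K\nb U_{K,t}(\ph_{K,t}),\quad\ph_{K,t}=\ph_{K/2}+t\eta_Ku_{K,t},\quad u_{K,0}=\om^{-1}q_K .
\end{equation}
For $K=K_0$, set $\ph_{K_0/2}=0$ and define $U_{K_0,t}$ with the covariance $\chi_{K_0}^2\om^{-2}$. Its derivatives are bounded in terms of $K_0$.

By Mehler's formula, $f_t(u)=\exp(-U_{K,t}(\ph_{K/2}+t\eta_Ku))$ satisfies
\[
-t\dt f_t=\operatorname{div}_{\mathfrak g}(\om^{-2}\nb f_t).
\]
This is the continuity equation for \eqref{transport}. Hence $q\mapsto(u_K)$ is a triangular diffeomorphism, and \emph{the modified Gibbs measure is the standard Gaussian measure in the coordinates $(q,p)$}. Moreover, for $K>K_0$,
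\begin{equation}\label{shift}
\|u_K-\om^{-1}q_K\|_{L^2}+\|\eta_K(u_K-\om^{-1}q_K)\|_{L^\infty}\les K^{-2\al}\ell_KR_K^3=o(K^\be).
\end{equation}

\begin{lemma}\label{L:TV}
On $[0,T]$, the path laws of the lifted systems with potentials $U_N(\ph_N)$ and $\cV^N$ differ by $O_T(K_0^{-A})$ in total variation, uniformly in $N$.
\end{lemma}

\begin{proof}
We introduce the modifications one scale at a time, starting from $N$. The first is covered by Lemma~\ref{L:large}. Once the scales $\ge K$ have been modified, $\ph_K$ has the law of $\chi_Ku$ under $\nu_K$. Also, $\ph_{K/2}$ equals $\chi_{K/2}^2\ph_K$ plus an independent Gaussian field of variance $O(K^{2\be})$. By Lemma~\ref{L:large}, the event $\ph_{K/2}\in B_{K/2}$ has probability $1-O(K^{-A})$ both before and after the next modification. The two densities are proportional on this event. Summing over $K$ gives the claim at time zero.

In the modified system, $\|\ph_K\|_{L^\infty}\le R_K/2$ except with probability $O(K^{-A})$. For $\ph_K-\ph_{K_0}$, this follows from \eqref{shift}. For $\ph_{K_0}$, use Lemma~\ref{L:large} when $K\le K_0^C$, and its Gaussian tail otherwise. The derivative $\dt\ph_K$ is Gaussian at each time, with variance $O(K^3)$. A union bound over a time grid of mesh $K^{-C}$ shows that every $\ph_K$ stays in the interior of $B_K$ on $[0,T]$, except with probability $O_T(K_0^{-A})$. The two forces agree there, so we conclude by using the same noise.
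\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:meas}]
In the modified system, \eqref{shift} bounds all moments of $\|u\|_{H^{-\be-\eps}}$ uniformly in $N$. A fixed Fourier mode depends on finitely many components. By Proposition~\ref{P:RG}(iv), their law converges to a limit that depends on $V$ only through $\lambda$. Letting $K_0\to\infty$ in Lemma~\ref{L:TV} proves the convergence of $\rho_N$.

Suppose that $\rho$ is Gaussian, and take $K_0=K$ and $N\to\infty$. Then the law of $\chi_Ku$ under $\nu_K$ is within $O(K^{-A})$ of a Gaussian law. Their densities have ratio $1+O(K^{-A/2})$ outside a set of probability $O(K^{-A/2})$. Translation by the constants $jK^{-3}$, $0\le j\le4$, changes the first density by a bounded factor on $B_K$. Hence some $\ph\in\frac12B_K$ has all five translates outside the exceptional set. The corresponding fourth difference of $U_K^\sharp$ is then $O(K^{-A/2})$. By Proposition~\ref{P:RG}(ii), it is comparable to $\lambda K^{-12}$, a contradiction.
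\end{proof}

\subsection{The generator}
From now on, constants may depend on $K_0$ and $V$. Let $\cL=\cL^L$ be the generator of the modified system.

Besides the Gaussian coordinates, we use \emph{$M$-coordinates}, for $K_0\le M\le L$. In these, $q_K$ is redefined as $\om u_K$ for $K\le M$ and is unchanged for $K>M$. The value $M=0$ refers to the Gaussian coordinates, with $\cV^0=0$. The variables $p$ and $(q_K)_{K>M}$ are always standard Gaussian and independent of the others.

For $K>M$, define $G_K$ by $\dot q_K=\om p_K+G_Kp$. The Hamiltonian part of $\cL$ has the bilinear form $\E[\nb_pg\cdot\nb_uf-\nb_ug\cdot\nb_pf]$. The chain rule therefore gives
\begin{equation}\label{gen}
\cL=\cL_0-\nb_u\cV^M\cdot\nb_p+\sum_{M<K\le L}\cA_K,
\end{equation}
where
\begin{gather*}
\cL_0=\om p\cdot\nb_q-\om q\cdot\nb_p+\Delta_p-p\cdot\nb_p,\\
\jb{g,\cA_Kf}=\E\big[\nb_{q_K}f\cdot G_K\nb_pg-\nb_{q_K}g\cdot G_K\nb_pf\big].
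\end{gather*}
The operator $\cA_K$ is antisymmetric and does not depend on $L$. The matrix $G_K$ depends only on $(q_{K'})_{K'\le K}$.

Let $\|G\|_{(j)}$ be the larger of the norms of the maps $v\mapsto\nb^j(Gv)$ and $v\mapsto\nb^j(G^Tv)$, where $v$ is a constant vector.

\begin{lemma}\label{L:gen}
For $K>M$, there is a decomposition $G_K=G_K'+G_K''$ such that, for all $j\ge0$,
\[
\|G_K\|_{(j)}\prec K^{3-3\al},\qquad\|G_K''\|_{(j)}\prec(1+M)K^{-\ka/2}.
\]
For every $\mu\ge1+M$, the part of $\cA_K$ coming from $G_K'$ equals $\nb^*\Omega_{K,\mu}\nb$, where $\Omega_{K,\mu}$ is a finite sum of matrices satisfying the conclusions of Proposition~\ref{P:tensor}.
\end{lemma}

\begin{proof}
Take $G_{K_0}'=0$. For $K>K_0$, put
\begin{gather*}
X_{K,t}=\om^{-1}\Big(\sum_{M<K'<K}\eta_{K'}q_{K'}+t\eta_Kq_K\Big),\qquad\pi_{K,t}=\sum_{K'<K}\eta_{K'}p_{K'}+t\eta_Kp_K,\\
G_K'p=\om^{-1}\eta_K\sum_{i\ge2}2i(2i-1)\bar a_{i,N}N^{(4-2i)\be}\int_0^1:\!X_{K,t}^{2i-2}\!:\pi_{K,t}\,dt .
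\end{gather*}
Since $K\le N$, Proposition~\ref{P:tensor} gives the last assertion.

We estimate derivatives in directions $g$ normalized by
\[
|g|_*=\max_{K'}K'^{-\be}\|\om^{-1}\eta_{K'}g_{K'}\|_{L^\infty}\le1 .
\]
This suffices. Indeed, the Hilbert-Schmidt norm in the derivative indices is the $L^2$-norm over independent standard Gaussian directions, and these satisfy $\E|g|_*^2\les\log L$.

By Proposition~\ref{P:RG}(i), the map \eqref{transport} at scale $K'$ changes $\ph_{K'}$ by a term whose $j$th derivative on $L^\infty$ is $O(\epsilon_{K'}R_{K'}^{1-j})$. Since $\prod(1+C\epsilon_{K'})<\infty$, induction on $j$ gives
\begin{equation}\label{phiX}
\|\nb^j(\ph_{K,t}-X_{K,t})\|_{L^\infty}\les K^{o(1)}(1+K^{\frac92-5\al}),\qquad j\ge0,
\end{equation}
when $M=0$. For general $M$, one adds a term $\prec M^\be$, coming from $\ph_M$.

Now differentiate \eqref{transport} in the direction $\dot u=p$, and write $\mathsf H_t=\nb^2U_{K,t}(\ph_{K,t})$. We find
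\[
\dot u_{K,t}-p_K=\om^{-2}\eta_K\int_t^1\mathsf H_s\big(\pi_{K,s}+s\eta_K(\dot u_{K,s}-p_K)\big)ds,\qquad G_Kp=\om(\dot u_{K,0}-p_K).
\]
The operator $\mathsf H_t$ and its derivatives are $\prec K^{2\be}$ on $L^2$. This gives the bound on $G_K$. It also shows that $G_Kp$ equals $\om^{-1}\eta_K\int_0^1\mathsf H_t\pi_{K,t}\,dt$ up to an operator $\prec K^{4\be-3\al}=K^{-\ka}$, with the same bound for derivatives.

If $K\ge L^\eps$, then \eqref{phiX} gives $\ph_{K,t}\in\frac9{10}B_K$ outside a negligible event. By Proposition~\ref{P:RG}(ii), replacing $U_{K,t}$ by $P_{K,t}$ costs $\prec K^{-\ka}$. Next, replace $\ph_{K,t}$ by $X_{K,t}$, and adjust the variance in the Hermite polynomials by $\sigma_M$ if $M>0$. This produces $G_K'$, at a cost
\[
\prec K^{\be-\al}(1+M^\be+K^{\frac92-5\al})\les(1+M)K^{-\ka/2}.
\]
For $K\le L^\eps$, the bound $K^{3-3\al}$ on both $G_K$ and $G_K'$ is enough, since $\eps$ is arbitrary.
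\end{proof}

The same estimates show that, for $j\ge1$, the $j$th derivatives of $\cV^M$ are $O_j(M^{Cj})$. So are those of the change from Gaussian to $M$-coordinates and of its inverse. In particular, being moderate does not depend on the coordinates.

\section{Dynamical weak universality}\label{S:dyn}

Let $z_t$ be the stationary modified process at level $L$, and write $\|\cdot\|$ for the $L^2$-norm in probability. The norms $\|\cdot\|_k$, and regularity, always refer to Gaussian coordinates.

\subsection{Time averages along the nonlinear flow}

\begin{proposition}\label{P:short}
\textup{(i)} If $F$ is regular, then $\|F(z_t)-F(S_tz_0)\|\prec t^{1/2}$ for $0\le t\le1$.

\noindent\textup{(ii)} Fix $\delta>0$ and $j\ge0$. Let $K>M$, $\mu\ge\max(L^\delta,1+M)$, and $\tau\le\mu^{-1}$. Then
\begin{equation}\label{opnorm}
\Big\|\int_0^\tau S_{-t}^{\otimes(j+1)}\,\nb^j\Omega_{K,\mu}(z_t)\,S_t\,dt\Big\|_{\mathrm{op}}\prec K^{-\ka/2}\tau^{1/2}.
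\end{equation}
\end{proposition}

\begin{proof}
We work in Gaussian coordinates. This is allowed in (ii), since $\Omega_{K,\mu}$ involves only variables common to both coordinate systems.

\smallskip\noindent
\textbf{Step 1: an isometric representation.} Let $\zeta$ be the isonormal Gaussian process formed by the initial datum and the noise. The solution of the linear equation with generator $\cL_0$ is $J_t\zeta$, where $J_tJ_t^*=1$. For $s\le t$, the operator $J_tJ_s^*$ is the damped linear propagator. Consequently,
\begin{equation}\label{holderJ}
\|S_{-t}J_t-S_{-s}J_s\|_{\mathrm{op}}\les|t-s|^{1/2}.
\end{equation}

Write $\sum_K\cA_K=b\cdot\nb$. The field $b$ is smooth, has linear growth, and has zero Gaussian divergence. Solve
\[
\dt\zeta_t=J_t^*b(J_t\zeta_t),\qquad\zeta_0=\zeta .
\]
By Duhamel's formula, $z_t=J_t\zeta_t$. This flow preserves the law of $\zeta$. Indeed, if $J_t$ is replaced by a step function, it is a composition of flows of $b$ on finite-dimensional Gaussian factors, and Gr\"onwall's inequality lets us pass to the limit.

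Hence $\mathcal T_tF=F(\zeta_t)$ is a multiplicative isometry. Let $\cA(t)$ denote $\sum_K\cA_K$ acting in the variable $J_t\zeta$. For moderate $F_t$, the chain rule gives
\begin{equation}\label{koop}
\dt(\mathcal T_tF_t)=\mathcal T_t\big(\dt F_t+\cA(t)F_t\big).
\end{equation}

\smallskip\noindent
\textbf{Step 2: Picard iteration.} Let $\tau\le L^{-\delta}$. Decompose $\cA(t)$ by Lemma~\ref{L:gen}, with $M=0$ and $\mu=1$. Its polynomial part has tensors
\[
(J_t^*)^{\otimes r}c=\big((S_{-t}J_t)^*\big)^{\otimes r}S_{-t}^{\otimes r}c .
\]
By \eqref{flat}, \eqref{holderJ}, and Lemma~\ref{L:young}, their integrals over $[s,t]$ have $\flat$-norm $\prec|t-s|^{1/2}$. The other part of $\cA(t)$ has norm $\prec1$ from $\|\cdot\|_{k+2}$ to $\|\cdot\|_k$ on moderate functions.

Say that a moderate path has \emph{size} $a$ if its $C_\tau^{1/2}$-norm with values in $\|\cdot\|_k$ is $\prec a$ for every $k$. By \eqref{fock} and Lemma~\ref{L:young}, the map $F\mapsto\int\cA(s)F_s\,ds$ multiplies sizes by $\tau^{1/2}\le L^{-\delta/2}$. Thus finitely many Picard iterations solve $\dt F+\cA(t)F=H$, forwards or backwards in time, up to an error $O(L^{-A})$ in $L^2$. The approximate solution has the size of the data and of $\int H$. By \eqref{koop}, the error is not amplified.

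For (i), solve backwards from $F(J_\tau\zeta)$ with $H=0$. By \eqref{koop}, $\|F(z_\tau)-F(J_\tau\zeta)\|\prec\tau^{1/2}$. The chaos expansion and \eqref{holderJ} give $\|F(J_\tau\zeta)-F(S_\tau z_0)\|\les\tau^{1/2}\|F\|_2$. This proves (i) for $t\le L^{-\delta}$. For larger $t$, the trivial bound loses $L^{\delta/2}$, and $\delta$ is arbitrary.

\smallskip\noindent
\textbf{Step 3: moments.} Let $\mathbf M$ be the random matrix in \eqref{opnorm}, and put $\gamma=K^{-\ka/2}\tau^{1/2}$. Then $\mathbf M=\int_0^\tau\mathcal T_t\mathsf M_t\,dt$, where $\mathsf M_t$ is the integrand with $J_t\zeta$ in place of $z_t$. As in Step 2, the map $F\mapsto\int\mathsf M_sF_s\,ds$ multiplies sizes by $\gamma$.

Given a vector-valued $F$ of size $a$, solve approximately
\[
\dt F_t+\cA(t)F_t=0,\quad F_0=F,\qquad\dt F_t'+\cA(t)F_t'=-\mathsf M_tF_t,\quad F_\tau'=0 .
\]
By \eqref{koop}, $\mathcal T_tF_t=F+O(L^{-A})$. Since $\mathcal T_t$ is multiplicative, it follows that
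\[
\mathbf MF=F_0'+O(L^{C-A})\quad\text{in }L^2,
\]
where $F_0'$ has size $a\gamma$. Here we used $\|\mathsf M_t\|_{\mathrm{op}}\prec L^C$, with $C$ independent of $A$. The same holds for $\mathbf M^*$.

Iterating from a constant unit vector $e$ gives $\|(\mathbf M^*\mathbf M)^ie\|\prec\gamma^{2i}$ for every fixed $i$. Summing over an orthonormal basis,
\[
\E\|\mathbf M\|_{\mathrm{op}}^{4i}\le\E\operatorname{Tr}(\mathbf M^*\mathbf M)^{2i}\prec L^3\gamma^{4i}.
\]
Markov's inequality with large $i$ proves (ii).
\end{proof}

\subsection{A space-time norm and twisted derivatives}
We consider moderate functions $\Phi$ with values in a finite-dimensional complex Hilbert space. This space carries a self-adjoint operator $\Xi$, called the \emph{phase}. Define
\begin{gather*}
\cB=-\cL+i\Xi,\qquad\cE_\tau=(1+\tau\cB)^{-1},\\
[\Phi]=\sup_{t>0}t^{-1/2}\|e^{-it\Xi}\Phi(z_t)-\Phi(z_0)\|,\qquad\tn\Phi_\mu=\mu^{1/2}\|\Phi\|+[\Phi].
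\end{gather*}
The derivatives $(\nb_q\pm i\nb_p)\Phi$ are given the phases $\Xi\mp\om$. Thus the new index is rotated by $S_{-t}$.

A change of phase by $O(\mu)$ gives an equivalent norm $\tn\cdot_\mu$. Call a $2\times2$ multiplier on one derivative index \emph{$\mu$-bounded} if it is bounded and its off-diagonal entries are $O(\mu/(\om+\mu))$. Its commutator with the phase is $O(\mu)$, so it acts boundedly for $\tn\cdot_\mu$.

For $\mu\ge1$, define $\D_\mu=(\D_\mu^+,\D_\mu^-)$ by
\[
\D_\mu^\pm=\frac{\om\nb_q+b_\pm\nb_p}{\mu^{1/2}(\om+\mu)},\qquad b_\pm=\pm i(\om+\mu)-\mu .
\]
We give $\D_\mu^\pm\Phi$ the phase $\Xi\mp(\om+\mu)$. We have
\[
[\om\nb_q+b\nb_p,\cL_0]=b(\om\nb_q+b\nb_p)-(b^2+b+\om^2)\nb_p,
\]
and therefore
\begin{equation}\label{comm}
[\D_\mu^\pm,\cL_0]=b_\pm\D_\mu^\pm+O(\mu^{1/2})\nb_p .
\end{equation}
Thus each twisted derivative is damped at rate $\mu$, and the error involves only $\nb_p$.

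We record two elementary facts. First, $\mu^{1/2}\D_\mu$ is a $\mu$-bounded multiple of $\nb$. Second, $\frac\om{\om+\mu}\nb_q\pm i\nb_p$ is a $\mu$-bounded multiple of $\mu^{1/2}\D_\mu$.

Fix $C_1\ge3$ large. For $\mu\ge M^{C_1}$ and $j\ge1$, we have in $M$-coordinates
\begin{equation}\label{lowpot}
|\D_\mu^j\nb_u\cV^M|\les_j1 .
\end{equation}

\begin{lemma}\label{L:basic}
Uniformly in $\tau>0$ and in the phase, the following hold.
\begin{enumerate}
\item[(i)] $\cE_\tau$ preserves moderate functions.
\item[(ii)] $\|\nb_p\Phi\|\le[\Phi]$ and $[\cE_\tau\Phi]\les[\Phi]$.
\item[(iii)] If $(\nu+\cB)\Phi=F$ with $\nu>0$, then $\nu\|\Phi\|^2+[\Phi]^2\les\sup_{s\ge0}|\jb{\cE_s^*\Phi,F}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use $L$-coordinates and $\mu=L^{C_1}$. Let $f_t=e^{t\cL}f$ with $f\in C_b^\infty$. By \eqref{gen}, \eqref{comm}, and \eqref{lowpot},
\[
(\dt-\cL)|\D_\mu^jf_t|^2\le-2|\nb_p\D_\mu^jf_t|^2+C_j\sum_{i<j}|\nb_p\D_\mu^if_t|^2 .
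\]
A suitable positive combination over $j\le k$ is therefore a subsolution, and
\[
|\D_\mu^kf_t|^2\les_ke^{t\cL}\sum_{j\le k}|\D_\mu^jf|^2 .
\]
Take $L^r$-norms, integrate in time, and argue by density.

(ii) Let $d(t)=\|e^{-it\Xi}\Phi(z_t)-\Phi(z_0)\|$. Then $d(t)^2/t\to2\|\nb_p\Phi\|^2$ as $t\to0$, and
\begin{equation}\label{dform}
2\operatorname{Re}\jb{\Phi,(1-\cE_\tau)\Phi}=\tau^{-1}\int_0^\infty e^{-t/\tau}d(t)^2\,dt .
\end{equation}
For $\Phi'=\cE_\tau\Phi$, this gives $\|\Phi-\Phi'\|^2+\tau\|\nb_p\Phi'\|^2\le\tau[\Phi]^2$. For $t\ge\tau$, compare the increment of $\Phi'$ with that of $\Phi$. For $t\le\tau$, It\^o's formula bounds it by $t\|\cB\Phi'\|+\sqrt{2t}\|\nb_p\Phi'\|$, and $\cB\Phi'=(\Phi-\Phi')/\tau$.

(iii) Testing with $\Phi$ bounds $\nu\|\Phi\|^2$. Since $d$ is subadditive, \eqref{dform} gives
\[
s^{-1}d(s)^2\les s^{-1}\operatorname{Re}\jb{\Phi,(1-\cE_s)\Phi}=\operatorname{Re}\jb{\cE_s^*\Phi,F-\nu\Phi}.\qedhere
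\]
\end{proof}

\subsection{Regularity of the resolvent}
Fix a small $\delta>0$. In this subsection we use $M$-coordinates with $M\sim L^\delta$. Put $\Lambda=M^{\ka/12}$, and let $\mu\ge M^{C_1}$ and $\mu'=\Lambda\mu$ be at most polynomial in $L$. For a word $\w$ in the letters $\mu$ and $\mu'$, let $\D^\w$ be the corresponding product of twisted derivatives.

\begin{lemma}\label{L:vertex}
For $K>M$ and moderate $\Phi,\Psi$, where $\Phi$ has the phase of $\D^\w\Psi$,
\[
|\jb{\Phi,[\D^\w,\cA_K]\Psi}|\prec\Lambda^{3/2}M^{-\ka/2}\big(\tn\Phi_{\mu'}+\tn{\D_{\mu'}\Phi}_{\mu'}\big)\max_{\w'\subsetneq\w}\tn{\D_{\mu'}\D^{\w'}\Psi}_{\mu'} .
\]
\end{lemma}

\begin{proof}
Consider an operator $\nb^*\Omega\nb$ whose matrix indices are Gaussian variables. Write each letter as $\D=\mathsf d\nb$, so that $\|\mathsf d\|_{\mathrm{op}}\les\mu^{-1/2}$. Since $[\nb_a,\nb_i^*]=\delta_{ai}$, the left-hand side is a sum of terms of two types:
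\begin{equation}\label{types}
\jb{\nb\Phi,(\D^{\w''}\Omega)\nb\D^{\w'}\Psi}\ \text{ with }\w''\ne\emptyset,\qquad\jb{\Phi,\mathsf d(\D^{\w''}\Omega)\nb\D^{\w'}\Psi}.
\end{equation}
In both, $\w'$ is a proper subword of $\w$.

\smallskip\noindent
\textbf{Case 1: $K^\al\le\mu'$.} We use only the bound $K^{3-3\al}$ on $G_K$. A letter falling on $G_K$ gains $\mu^{-3/2}K^\al$, since $G_K$ depends only on $q$-variables of frequency at most $K$. Also,
\[
\|\nb_pF\|\les\tn{\D_{\mu'}F}_{\mu'},\qquad\|\nb_{q_K}F\|\les\mu'K^{-\al}\tn{\D_{\mu'}F}_{\mu'}.
\]
Exactly one of the two matrix indices is a $q_K$-index. The two types in \eqref{types} therefore contribute the factors
\[
K^{3-3\al}\mu^{-3/2}\mu'\le\Lambda^{3/2}K^{-\ka/2},\qquad\Lambda^{1/2}K^{3-4\al}\le\Lambda^{1/2}K^{-\ka/2}.
\]

\smallskip\noindent
\textbf{Case 2: $K^\al>\mu'$.} Now use Lemma~\ref{L:gen} with parameter $\mu'$. By Proposition~\ref{P:tensor}, every gradient occurring in \eqref{types} is a $\mu'$-bounded multiple of $\mu'^{1/2}\D_{\mu'}$. The part $G_K''$ contributes a factor $M\mu^{-1/2}\le M^{-\ka/2}$.

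For the polynomial part, we claim that
\begin{equation}\label{bilin}
|\jb{F,(\nb^j\Omega_{K,\mu'})F'}|\prec K^{-\ka/2}\mu'^{-1/2}\tn F_{\mu'}\tn{F'}_{\mu'},
\end{equation}
provided the indices on which the matrix does not act have the same phases in $F$ and $F'$. By stationarity, the left-hand side equals its time average along $z_t$ over $[0,1/\mu']$. Remove the phases from $F$ and $F'$. The common phases cancel, and the matrix becomes the integrand in \eqref{opnorm}.

Now freeze $F$ and $F'$ on dyadic intervals, as in Lemma~\ref{L:young}. By \eqref{opnorm}, the first term is $\prec K^{-\ka/2}\mu'^{1/2}\|F\|\|F'\|$. By \eqref{opnorm}, stationarity, and Cauchy-Schwarz, each of the $O(\log L)$ refinements contributes
\[
\prec K^{-\ka/2}\big([F]\|F'\|+\|F\|[F']\big).
\]
This proves \eqref{bilin}.

In \eqref{types}, move the multipliers $\mathsf d$ onto $\Phi$. There is at least one, and it gains $\mu^{-1/2}$. The gradients cost at most $\mu'$. The total factor is $K^{-\ka/2}\mu'^{1/2}\mu^{-1/2}=\Lambda^{1/2}K^{-\ka/2}$.
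\end{proof}

\begin{proposition}\label{P:reg}
Let $h$ be a fixed $C_b^\infty$ function of finitely many Gaussian coordinates. Then $f=(1-\tau\cL^L)^{-1}h$ is regular and $[f]\prec1$, uniformly in $0<\tau\le1$ and $N\ge L$.
\end{proposition}

\begin{proof}
Let $\mathrm H(\mu)$ be the following statement.
\begin{quote}
If $\Psi$ is a moderate family, with any phases, and $\tn{\D_\mu^k\Psi}_\mu\prec1$ for all $k$, then the same bounds hold for $\cE_\tau\Psi$, uniformly in $\tau>0$.
\end{quote}
The reflection $p\mapsto-p$ exchanges $\cL$ with $\cL^*$. After reversing the phases, it preserves these norms up to constants. Hence $\mathrm H(\mu)$ also applies to $\cE_\tau^*$.

\smallskip\noindent
\textbf{Step 1: the differentiated equation.} Let $\Psi$ be as in $\mathrm H(\mu)$, let $\Phi=\cE_\tau\Psi$, and let $\w$ be a nonempty word. Let $\nu$ be $\tau^{-1}$ plus the sum of its letters. By \eqref{gen}, \eqref{comm}, and \eqref{lowpot},
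\[
(\nu+\cB)\D^\w\Phi=\tau^{-1}\D^\w\Psi+F_1+F_2,
\]
where
\[
\|F_1\|\les\nu^{1/2}\max_{\w'\subsetneq\w}[\D^{\w'}\Phi],\qquad F_2=\sum_{K>M}[\D^\w,\cA_K]\Phi .
\]
Put $\Phi_\w=\D^\w\Phi-(\tau\nu)^{-1}\cE_{1/\nu}\D^\w\Psi$, so that $(\nu+\cB)\Phi_\w=F_1+F_2$. Lemma~\ref{L:basic} gives
\begin{equation}\label{main}
\tn{\D^\w\Phi}_\mu^2\les\tn{\D^\w\Psi}_\mu^2+\max_{\w'\subsetneq\w}[\D^{\w'}\Phi]^2+\sup_{s\ge0}|\jb{\cE_s^*\Phi_\w,F_2}| .
\end{equation}
The last term may be replaced by $\mu^{-1}\|F_2\|^2$. For the empty word, $\tn\Phi_\mu\les\tn\Psi_\mu$.

\smallskip\noindent
\textbf{Step 2: $\mathrm H(\mu)$ holds for $\mu\ge L^{C_1}$.} Write $\cA_K$ as the vector field $G_Kp\cdot\nb_{q_K}+b_K(q)\cdot\nb_p$. The $j$th derivatives of its coefficients are $\prec L^{C(j+1)}$, whereas each $q$-derivative in $\D_\mu$ carries a factor $\mu^{-3/2}\om$. For large $C_1$, the largest term in $[\D_\mu^k,\cA_K]$ is therefore the one in which a single $\nb_p$ falls on $p$. Its coefficient is $\prec\mu K^{3-4\al}$. Hence
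\[
\mu^{-1/2}\|F_2\|\prec M^{-\ka/2}\sum_{j\le k}\tn{\D_\mu^j\Phi}_\mu .
\]
The term $j=k$ is absorbed in \eqref{main}, and we conclude by induction on $k$.

\smallskip\noindent
\textbf{Step 3: $\mathrm H(\mu')$ implies $\mathrm H(\mu)$.} The operator $\D_{\mu'}$ is a $\mu'$-bounded multiple of $\Lambda^{-1/2}\D_\mu$. Conversely, $\D_\mu$ is a $\mu'$-bounded multiple of $\Lambda^{3/2}\D_{\mu'}$. Also,
\[
\tn\cdot_\mu\le\tn\cdot_{\mu'}\le\Lambda^{1/2}\tn\cdot_\mu .
\]
It follows that $\tn{\D^\w\Psi}_\mu\prec1$ for every word. We prove the same for $\Phi$, by induction on the number $j$ of letters equal to $\mu$.

First, every word with $j$ such letters satisfies the weaker bound
\begin{equation}\label{weak}
\tn{\D^\w\Phi}_{\mu'}\prec\Lambda^2 .
\end{equation}
For $j=0$, this follows from $\mathrm H(\mu')$. For $j\ge1$, replace one letter $\mu$ by $\mu'$ and use the induction hypothesis.

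Appending letters $\mu'$ does not change $j$. Thus \eqref{weak} and two applications of $\mathrm H(\mu')$, to $\cE_{1/\nu}$ and to $\cE_s^*$, give
\[
\tn{\D_{\mu'}^k\cE_s^*\Phi_\w}_{\mu'}\prec\Lambda^2\qquad\text{for all }k .
\]
By Lemma~\ref{L:vertex}, the last term of \eqref{main} is $\prec\Lambda^{11/2}M^{-\ka/2}\le1$. A second induction, on the length of $\w$, now gives $\tn{\D^\w\Phi}_\mu\prec1$.

\smallskip\noindent
\textbf{Step 4: conclusion.} After a number of applications of Step 3 that is bounded independently of $L$, we obtain $\mathrm H(\mu)$ for $\mu=M^{C_1}$.

The functions $\D_\mu^kh$ depend on a fixed number of components and have bounded derivatives. Proposition~\ref{P:short}(i) therefore gives $[h]\prec1$ and $\tn{\D_\mu^kh}_\mu\prec\mu^{1/2}$. For times below $L^{-C}$, we use It\^o's formula instead. Hence $[f]\prec1$ and $\|\D_\mu^kf\|\prec1$. Returning to Gaussian coordinates gives $\|f\|_k\prec M^{Ck}$. Since $\delta$ is arbitrary, $f$ is regular.
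\end{proof}

\subsection{Proof of Theorem~\ref{T:dyn}}
We first compare consecutive levels.

\begin{proposition}\label{P:cauchy}
Let $h$ be as in Proposition~\ref{P:reg}, and put $f^L=(1-\tau\cL^L)^{-1}h$. Then
\[
\|f^{2L}-f^L\|^2\les_h\tau L^{-\ka/3},
\]
uniformly in $0<\tau\le1$ and $N\ge2L$.
\end{proposition}

\begin{proof}
In Gaussian coordinates, \eqref{gen} gives $(1-\tau\cL^{2L})(f^{2L}-f^L)=\tau\cA_{2L}f^L$. Since $\cL^{2L}$ is dissipative and $\cA_{2L}$ is antisymmetric,
\[
\|f^{2L}-f^L\|^2\le\tau\jb{f^{2L},\cA_{2L}f^L}.
\]
By Lemma~\ref{L:gen} and Proposition~\ref{P:reg}, the part $G_{2L}''$ contributes $\prec L^{-\ka/2}$ to the pairing.

Let $f$ be $f^L$ or $f^{2L}$. Propositions~\ref{P:reg} and~\ref{P:short}(i), applied at the level of $f$, give $\|f\circ S_t-f\|\prec t^{1/2}$. For $t\ge L^{-C}$, interpolate with the bounds on arbitrarily high derivatives. For smaller $t$, use $\|\dt(f\circ S_t)\|_k\prec L$. It follows that $t\mapsto f\circ S_t$ has $C_1^{1/2}$-norm $\prec1$ with values in every $\|\cdot\|_k$.

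The Gaussian measure is invariant under $S_t$. In the polynomial part of the pairing, we may therefore replace both functions by their compositions with $S_t$, replace $c$ by $S_{-t}^{\otimes r}c$, and average over $t\in[0,1]$. By \eqref{flat} with $\mu=1$, \eqref{fock}, and Lemma~\ref{L:young}, the result is $\prec L^{-\ka/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dyn}]
Fix $K_0$. Extend $\cL^N$ by $\cL_0$ to the components $K>N$. All the semigroups then act on the $L^2$-space of one infinite product of Gaussian measures.

For fixed $L$, Proposition~\ref{P:RG}(iv) shows that the coefficients of the finite-dimensional system \eqref{lift} and the maps \eqref{transport} converge as $N\to\infty$. Thus $f^L$ converges. By Proposition~\ref{P:cauchy},
\[
\|f^N-f^L\|\les\tau^{1/2}L^{-\ka/6}
\]
uniformly in $N$. Hence $(1-\tau\cL^N)^{-1}$ converges strongly for each $\tau\le1$. The same estimate with $L$ fixed shows that $f^N\to h$ as $\tau\to0$, uniformly in $N$. The limiting resolvent therefore has dense range.

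The Trotter-Kato theorem \cite[Theorem~III.4.9]{EN} states that contraction semigroups converge strongly, locally uniformly in time, when their resolvents converge strongly to an operator with dense range. Thus $e^{t\cL^N}$ converges to a strongly continuous Markov semigroup, and the finite-dimensional distributions of the modified process converge. The limit depends on $V$ only through $\lambda$.

Each Fourier mode of $(u,\dt u)$ is a function of finitely many coordinates, and this function converges as $N\to\infty$. Letting $K_0\to\infty$ in Lemma~\ref{L:TV} proves convergence of the finite-dimensional distributions for \eqref{macro}. The limit is stationary and stochastically continuous, and has marginal $\rho\otimes\mathfrak w$. The velocity modes are Gaussian and are stochastically continuous uniformly in $N$. Hence the identity $u_N(t)-u_N(0)=\int_0^t\dt u_N$ passes to the limit.

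For tightness, recall that in the modified system all moments of $\|u(t)\|_{H^{-\be-\eps}}$ and $\|\dt u(t)\|_{H^{-2}}$ are bounded uniformly in $N$. Interpolation and Kolmogorov's criterion give tightness in $C([0,T];H^{-\be-2\eps})$. Lemma~\ref{L:TV} transfers this to $u_N$.

It remains to prove the Markov property. Write $\vec u=(u,\dt u)$, and fix $t\ge0$, $\eps>0$, and a bounded continuous function $h$ of finitely many modes. Apply Lemma~\ref{L:TV} with $K_0$ large, together with the strong convergence of the semigroups. For all large $N$, the conditional expectation $\E[h(\vec u_N(t))\,|\,\vec u_N(0)]$ is then within $\eps$ in $L^1$ of a fixed bounded continuous function of finitely many lifted variables. Averaging over the auxiliary linear components, which are independent of $\vec u_N$, we may take this to be a function $h'$ of finitely many modes of $\vec u_N(0)$. The Markov property of $\vec u_N$ now gives, in the limit,
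\[
\big|\E\big[F\,\big(h(\vec u(s+t))-h'(\vec u(s))\big)\big]\big|\le\eps
\]
for every $F$ with $|F|\le1$ that is measurable with respect to the path up to time $s$. Since $\eps$ is arbitrary, $\vec u$ is a Markov process.
\end{proof}

\end{document}
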